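\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hh}{\tfrac12}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dmu}{\,\mathrm{d}\mu(\lambda)}
\newcommand{\hu}{\widehat{u}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Universal optimality of stripes]{Extremal functions and the universal optimality of stripes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 41A30, 42B05, 49Q20. Secondary 42A10, 82B20.}
\keywords{extremal minorant, exponential type, universal optimality, stripes}

\begin{abstract}
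Among periodic functions on $\R^d$, $d\le 7$, with values $\pm1$ and a given interface area per unit volume, we show that equally spaced flat layers are the only minimizers of every energy whose Fourier multiplier is a nonconstant completely monotone function of $|\xi|^2$. This determines the ground states of the sharp interface Ohta--Kawasaki energy at equal volume fractions, and of its screened, fractional and dipolar analogues. A discrete version holds in all dimensions. It shows that stripes of each width $h\ge2$ are the ground states of the dipolar Ising model on an interval of couplings. The proofs use the Beurling--Selberg minorant of the Gaussian.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a lattice in $\R^d$ and put $\T=\R^d/\Lambda$. A \emph{pattern} is a function $u:\R^d\to\{-1,1\}$ that is periodic with respect to some such lattice, and for which $\{u=1\}$ has finite perimeter in $\T$. Functions that agree almost everywhere are identified. We write $P(u)$ for this perimeter divided by the volume $|\T|$, and $\langle\,\cdot\,\rangle$ for the mean over $\T$. With $e(t)=e^{2\pi it}$, the Fourier coefficients $\hu(\xi)=\langle u(x)e(-\xi\cdot x)\rangle$ are indexed by the dual lattice and satisfy $\sum|\hu(\xi)|^2=1$. For a decreasing function $f$ we consider the problem of minimizing
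\begin{equation}\label{prob}
\sum_{\xi} f(|\xi|)\,|\hu(\xi)|^2
\end{equation}
over all patterns with a given value of $P(u)$. In a variant of the problem the constraint is dropped and $P(u)$ is added to \eqref{prob}. The minimizers are then called ground states. The natural candidate is
\[
s_p(x)=\sgn(\cos\pi p x_1),\qquad P(s_p)=p.
\]
We call the images of $s_p$ under rigid motions \emph{stripes of density $p$}.

In one variable, $\sgn(\cos\pi x)$ is a central object in the theory of extremal functions of exponential type, for which see Vaaler \cite{V}. Carneiro and Vaaler \cite{CV3} integrate against it to find the best approximations in $L^1(\R)$ to $e^{-\lambda|x|}$, $\log|x|$ and $|x|^\alpha$. Its frequencies, the points of $\Z+\hh$, are the interpolation nodes of the extremal minorants constructed in \cite{GV}, \cite{CV2} and \cite{CLV}.

Problem \eqref{prob} has a separate history. For $f(x)=x^{-2}$ it is the sharp interface form of the model of Ohta and Kawasaki \cite{OK} for diblock copolymers. Other choices describe magnetic films \cite{KE}. The ground states have long been expected to be stripes. For $d=1$, results of this kind are due to M\"uller \cite{M} and to Giuliani, Lebowitz and Lieb \cite{GLL}. For the Coulomb energy with $d\ge2$, Alberti, Choksi and Otto \cite{ACO} proved that the energy of a minimizer is uniformly distributed, and lamellar minimizers are known for weak coupling \cite{ST} and in thin domains \cite{MS}. Giuliani and Seiringer \cite{GS} obtained striped ground states on $\Z^d$ for the interaction $|z|^{-q}$, when $q>2d$ and the coupling is close to its critical value. Continuum results, also for fast decay and nearly critical coupling, are in \cite{GR}, \cite{DR1} and \cite{DR2}. The dipolar case $d=2$, $q=3$ is treated in \cite{FG} within a restricted class of configurations. To our knowledge the Coulomb and dipolar problems on large domains have remained open for every $d\ge 2$.

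Our aim is to solve \eqref{prob}, for $d\le7$, for a class of functions that contains these examples and the three families of \cite{CV3}. We begin with the Gaussian. For $\lambda>0$ and $p\ge0$ put
\begin{equation}\label{ES}
E(\lambda,u)=\sum_\xi e^{-\pi\lambda|\xi|^2}|\hu(\xi)|^2,\qquad
S(\lambda,p)=\frac{8}{\pi^2}\sum_{n=0}^\infty\frac{e^{-\pi\lambda p^2(n+\frac12)^2}}{(2n+1)^2},
\end{equation}
so that $E(\lambda,s_p)=S(\lambda,p)$.

\begin{theorem}\label{thm1}
Let $1\le d\le7$ and $\lambda>0$, and let $u$ be a pattern with $P(u)=p>0$.
\begin{itemize}
\item[(i)] We have $E(\lambda,u)\ge S(\lambda,p)$.
\item[(ii)] Equality holds if and only if $u$ consists of stripes of density $p$.
\end{itemize}
\end{theorem}

The extremal pattern does not depend on $\lambda$. Theorem \ref{thm1} is thus an analogue, for interfaces, of the universal optimality of point configurations introduced by Cohn and Kumar \cite{CK} and proved in dimensions $8$ and $24$ in \cite{CKMRV}. It also allows us to integrate in $\lambda$. Let $\mu$ be a nonzero Borel measure on $(0,\infty)$ with
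\begin{equation}\label{mu}
\int_0^\infty\lambda^{1/2}e^{-\epsilon\lambda}\dmu<\infty\quad\text{for every }\epsilon>0,
\end{equation}
and define
\[
f_\mu(x)=\int_0^\infty\big\{e^{-\pi\lambda x^2}-e^{-\pi\lambda}\big\}\dmu,\qquad
\E_\mu(u)=\sum_\xi f_\mu(|\xi|)\,|\hu(\xi)|^2 .
\]
Here $f_\mu(x)$ is finite for $x\ne0$, while $f_\mu(0)$ may be $\infty$. We use the convention $0\cdot\infty=0$. By Bernstein's theorem, every nonconstant completely monotone function of $x^2$ differs from some $f_\mu$ by a constant. Such a constant has no effect on the problem.

\begin{theorem}\label{thm2}
Let $1\le d\le7$, assume \eqref{mu}, and let $u$ be a pattern with $P(u)=p>0$.
\begin{itemize}
\item[(i)] The series $\E_\mu(u)$ has a value in $(-\infty,\infty]$, and $\E_\mu(s_p)$ is finite.
\item[(ii)] We have
\[
\E_\mu(u)\ge\E_\mu(s_p)=\frac{8}{\pi^2}\sum_{n=0}^\infty\frac{f_\mu\big((n+\hh)p\big)}{(2n+1)^2}.
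\]
\item[(iii)] Equality holds if and only if $u$ consists of stripes of density $p$.
\end{itemize}
\end{theorem}

The next result identifies the ground states, and also the patterns of nearly minimal energy.

\begin{theorem}\label{thm3}
Let $1\le d\le7$, assume \eqref{mu}, and put $\F(u)=P(u)+\E_\mu(u)$.
\begin{itemize}
\item[(i)] If $\int\lambda^{1/2}\dmu\le\pi/2$, the minimizers of $\F$ are the two constant patterns.
\item[(ii)] If $\pi/2<\int\lambda^{1/2}\dmu\le\infty$, then $p\mapsto\F(s_p)$ has a unique minimum point $p_*>0$. The minimizers of $\F$ over all patterns are the stripes of density $p_*$.
\item[(iii)] In case {\rm(ii)}, let $u_n$ be patterns, with arbitrary periods, such that $\F(u_n)\to\F(s_{p_*})$. Fix $R>0$ and $\epsilon>0$. Then the proportion of points $x$ for which $u_n$ is within $\epsilon$, in $L^1(B(x,R))$, of some stripes of density $p_*$ tends to $1$.
\end{itemize}
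\end{theorem}

The torus $\R^d/L\Z^d$ carries stripes of density $2k/L$ for every positive integer $k$. So part (iii) applies to the minimizers on this torus as $L\to\infty$, whether or not the optimal stripes fit.

As a first illustration, take $\mu$ to be a multiple of Lebesgue measure. If $\langle u\rangle=0$ and $-\Delta v=u$, Theorem \ref{thm2} gives
\begin{equation}\label{coulomb}
P(u)^2\,\big\langle|\nabla v|^2\big\rangle\ge\frac1{12}.
\end{equation}
Hence the Ohta--Kawasaki energy satisfies, for every $\gamma>0$,
\[
P(u)+\gamma\,\big\langle|\nabla v|^2\big\rangle\ge\frac32\Big(\frac\gamma6\Big)^{1/3},
\]
with equality exactly for flat layers of width $(6/\gamma)^{1/3}$. By reflection, the same bound holds in a box with Neumann conditions.

The measures $\lambda^{s/2-1}\dd\lambda$ with $s>-1$ lead to powers and, at $s=0$, to the logarithm. For $s>0$ we obtain
\[
\sum_\xi|\xi|^{-s}|\hu(\xi)|^2\ge\frac8{\pi^2}\Big(\frac2{P(u)}\Big)^s\big(1-2^{-s-2}\big)\zeta(s+2).
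\]
For $-1<s<0$ the inequality is reversed, so stripes maximize each fractional perimeter among patterns of given perimeter. The theorems also apply to the screened multiplier $(a^2+x^2)^{-1}$, and to the magnetostatic energy of a film of thickness $a$, whose multiplier is
\[
\frac{1-e^{-2\pi a|x|}}{2\pi a|x|}=\int_0^1e^{-2\pi at|x|}\dd t .
\]
They apply as well to the convolution kernel $(1+|z|)^{-q}$, for every $q>d$ and every coupling.

Letting $\lambda\to\infty$ gives a sharp form, in several variables, of the classical fact that a best $L^1$ approximation by trigonometric polynomials of degree $N$ interpolates at $2N+2$ points or more.

\begin{corollary}\label{cor}
Let $1\le d\le7$ and $\delta>0$.
\begin{itemize}
\item[(i)] If a pattern satisfies $\hu(\xi)=0$ for $|\xi|<\delta/2$, then $P(u)\ge\delta$, with equality only for stripes.
\item[(ii)] Let $F:\T\to\R$ be continuous, and let $k$ be a best approximation to $F$ in $L^1(\T)$ by real trigonometric polynomials with frequencies in $|\xi|<\delta/2$. Then the set $\{F=k\}$ has $(d-1)$-dimensional Hausdorff measure at least $\delta|\T|$.
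\end{itemize}
\end{corollary}

Poisson summation leads to a discrete version, with no restriction on the dimension. A \emph{spin configuration} is a periodic function $\sigma:\Z^d\to\{-1,1\}$. Now $\langle\,\cdot\,\rangle$ is the mean over a period, and $P(\sigma)$ is the number of disagreeing nearest neighbor pairs per site. \emph{Stripes of width $h$} are the configurations $(-1)^{\lfloor(x_i+a)/h\rfloor}$ with $a\in\Z$. For a Borel measure $\mu$ on $(0,\infty)$ put
\[
W(z)=\int_0^\infty e^{-\pi|z|^2/\lambda}\dmu,\qquad
H(\sigma)=\sum_{z\ne0}W(z)\,\big\langle\sigma(x)\sigma(x+z)\big\rangle .
\]

\begin{theorem}\label{thm4}
Let $d\ge1$ and $h\ge2$ be integers, and assume that $0<\sum_{z\ne0}W(z)<\infty$.
\begin{itemize}
\item[(i)] Among spin configurations with $P(\sigma)=1/h$, the minimizers of $H$ are the stripes of width $h$.
\item[(ii)] There is a nonempty open interval $I_h\subset(0,\infty)$ such that, for $J\in I_h$, the minimizers of $JP+H$ among all spin configurations are the stripes of width $h$.
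\end{itemize}
\end{theorem}

This includes $W(z)=|z|^{-q}$ for every $q>d$, and in particular the dipolar Ising model on $\Z^2$.

The proofs follow the linear programming scheme of \cite{CK}. The constraint that we use is the classical bound for the slope of an autocorrelation in terms of the perimeter (see \cite{G}, and \cite{KS} for its use in nonlocal perimeter problems). The mechanism can be seen in the case $d=3$ of \eqref{coulomb}. The function equal to $(8\pi|z|)^{-1}$ for $|z|<1/p$, and to $0$ elsewhere, has Fourier transform $\sin^2(\pi|\xi|/p)/(4\pi^2|\xi|^2)$. This is a minorant of the Coulomb multiplier. The mean of $\langle u(x)u(x+z)\rangle$ over the sphere $|z|=r$ is at least $1-pr$. Therefore
\[
\big\langle|\nabla v|^2\big\rangle\ge\frac12\int_0^{1/p}r(1-pr)\dd r=\frac1{12p^2}.
\]
In general we use the minorant of the Gaussian found by Carneiro, Littmann and Vaaler \cite{CLV}, together with a positivity property of its extension to $\R^7$.

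Three questions are left open. We do not know whether Theorem \ref{thm1} holds for $d\ge8$. We do not treat a prescribed nonzero mean. We also do not determine the ground states on $\Z^d$ for couplings between the intervals $I_h$.

\section{The extremal minorant}

For $\lambda>0$ and real $t$ let $g(\lambda,t)=\lambda^{-1/2}e^{-\pi t^2/\lambda}$, and define
\begin{equation}\label{defm}
m(\lambda,t)=\sum_{j\in\Z}(-1)^j(j+1)\,g(\lambda,t+j).
\end{equation}
Primes denote derivatives in the second variable, and we often suppress $\lambda$. Both $g$ and $m$ satisfy the heat equation, so
\begin{equation}\label{heat}
4\pi\,\partial_\lambda m=m''.
\end{equation}
The term $j=-1$ in \eqref{defm} vanishes, and $|t+j|\ge1$ when $0\le t\le1$ and $j\notin\{-1,0\}$. Hence
\begin{equation}\label{small}
\|m(\lambda,\cdot)-g(\lambda,\cdot)\|_{C^2[0,1]}\to0\quad\text{as }\lambda\to0.
\end{equation}

\begin{lemma}\label{lem1}
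The function $m$ is positive for $0\le t<\hh$ and for $\hh<t<1$. There is a positive continuous function $b(\lambda)$, tending to $0$ as $\lambda\to0$, such that
\begin{equation}\label{bdry}
m(1)=m''(1)=0,\qquad m'(0)=b,\qquad m'(1)=-b.
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
\Theta(t)=\sum_{j\in\Z}(-1)^jg(t+j),\qquad N(t)=\sum_{j\in\Z}(-1)^jj\,g(t+j).
\]
Then $\Theta$ is even, $N$ is odd, and
\begin{equation}\label{split}
m(t)=\Theta(t)+N(t),\qquad m(1-t)=N(t).
\end{equation}
This gives \eqref{bdry} with $b=N'(0)$. By \eqref{small}, $b\to0$ as $\lambda\to0$.

Let $q=e^{-\pi/\lambda}$. Jacobi's triple product gives $\Theta=g\,\Pi$, where
\begin{equation}\label{triple}
\Pi(t)=\sum_{j\in\Z}(-1)^jq^{j^2+2jt}=\prod_{n=1}^\infty(1-q^{2n})(1-q^{2n-1+2t})(1-q^{2n-1-2t}).
\end{equation}
From the series we see that $N=-\frac{\lambda}{2\pi}g\,\Pi'$. Logarithmic differentiation of the product then yields, for $|t|<\hh$,
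\[
N(t)=2\,\Theta(t)\sinh\Big(\frac{2\pi t}\lambda\Big)\sum_{n=1}^\infty\frac{q^{2n-1}}{(1-q^{2n-1+2t})(1-q^{2n-1-2t})}.
\]
Thus $\Theta>0$ on $[0,\hh)$, $N>0$ on $(0,\hh)$, and $N'(0)>0$. The lemma follows from \eqref{split}.
\end{proof}

We now set
\begin{equation}\label{defL}
L(\lambda,x)=2\int_0^1m(\lambda,t)\cos(2\pi xt)\dd t .
\end{equation}
This function has exponential type $2\pi$, and it is the extremal minorant of $e^{-\pi\lambda x^2}$ from \cite{CLV}. We derive the property we need directly from the heat equation.

\begin{lemma}\label{lem2}
For all real $x$ we have
\begin{equation}\label{minor}
e^{-\pi\lambda x^2}-L(\lambda,x)=\beta(\lambda,x)\cos^2\pi x,
\end{equation}
where
\[
\beta(\lambda,x)=\frac1\pi\int_0^\lambda b(s)\,e^{-\pi(\lambda-s)x^2}\dd s>0 .
\]
\end{lemma}

\begin{proof}
We differentiate \eqref{defL}, apply \eqref{heat}, and integrate by parts twice. By \eqref{bdry} the result is
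\[
\partial_\lambda L=-\frac{b}{2\pi}(1+\cos2\pi x)-\pi x^2L .
\]
By \eqref{small}, $L(\lambda,x)\to1$ as $\lambda\to0$. Solving this linear equation in $\lambda$ gives \eqref{minor}.
\end{proof}

\section{Spherical means}

Let $\mathrm{d}\omega$ be the uniform probability measure on the sphere $S^6\subset\R^7$. The variable $|\omega_1|$ has density $\frac{15}8(1-s^2)^2$ on $[0,1]$, and so
\begin{equation}\label{mean}
\int_{S^6}|\omega_1|\dd\omega=\frac5{16}.
\end{equation}
For $y\in C[0,1]$ and $0\le r\le1$ we define
\[
Ay(r)=\int_{S^6}y(r|\omega_1|)\dd\omega=\frac{15}8\int_0^1(1-s^2)^2y(rs)\dd s .
\]
In the next section we will control $Ay$ and will need to bound $\int m\,y$. The following two lemmas make this possible.

\begin{lemma}\label{lem3}
The function $\phi(\lambda,r)=15r\,m-6r^2m'+r^3m''$ is nonnegative for $\lambda>0$ and $0\le r\le1$.
\end{lemma}

\begin{proof}
We have
\[
\phi'=15m+3rm'-3r^2m''+r^3m''',\qquad \phi''=18m'-3rm''+r^3m''''.
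\]
Together with \eqref{heat}, this gives
\begin{equation}\label{pde}
4\pi\,\partial_\lambda\phi=\phi''-\frac6r\,\phi'+\frac{90}r\,m\qquad(0<r<1).
\end{equation}
Let $\epsilon>0$ and consider $\phi+\epsilon\lambda$ on a rectangle $[\lambda_0,\lambda_1]\times[0,1]$. Suppose it has a minimum with $\lambda>\lambda_0$ and $0<r<1$. At that point $\partial_\lambda\phi\le-\epsilon$, $\phi'=0$ and $\phi''\ge0$. Since $m\ge0$, this contradicts \eqref{pde}. On the sides of the rectangle we have $\phi(\lambda,0)=0$ and $\phi(\lambda,1)=6b>0$. Letting $\epsilon\to0$, we conclude that
\[
\min_r\phi(\lambda_1,r)\ge\min_r\phi(\lambda_0,r).
\]
Finally, with $a=2\pi r^2/\lambda$,
\[
15r\,g-6r^2g'+r^3g''=r\,(15+5a+a^2)\,g\ge0 .
\]
So \eqref{small} shows that $\min_r\phi(\lambda_0,r)\to0$ as $\lambda_0\to0$.
\end{proof}

\begin{lemma}\label{lem4}
Let $y\in C[0,1]$ be real valued, and suppose that $\rho=Ay$ is nondecreasing. Then
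\[
\int_0^1m(t)\,y(t)\dd t\ge\int_0^1m(t)\,\rho(t)\dd t .
\]
\end{lemma}

\begin{proof}
Since $r^5\rho(r)=\frac{15}8\int_0^r(r^2-t^2)^2y(t)\dd t$, the function $\rho$ is $C^1$ on $(0,1]$, and
\begin{equation}\label{rhoprime}
r\rho'(r)=\frac{15}8\int_0^1(1-s^2)(5s^2-1)\,y(rs)\dd s .
\end{equation}
By Lemmas \ref{lem1} and \ref{lem3}, it suffices to prove, for every $y\in C[0,1]$, the identity
\begin{equation}\label{ident}
15\int_0^1m\,(y-\rho)\dd t=\int_0^1\phi\,\rho'\dd r+b\,\rho'(1).
\end{equation}
The function $\phi(r)/r$ is bounded, so by \eqref{rhoprime} both sides are continuous linear functionals on $C[0,1]$. We may therefore take $y(t)=t^n$. Then $\rho(r)=c_nr^n$, where
\[
c_n=\frac{15}{(n+1)(n+3)(n+5)}.
\]
Write $m_n=\int_0^1m(t)t^n\dd t$. Integration by parts and \eqref{bdry} give
\begin{align*}
\int_0^1\phi(r)\,nr^{n-1}\dd r+nb&=\big\{15n+6n(n+1)+n(n+1)(n+2)\big\}m_n\\
&=\big\{(n+1)(n+3)(n+5)-15\big\}m_n .
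\end{align*}
After multiplication by $c_n$, both sides of \eqref{ident} are seen to equal $15(1-c_n)m_n$.
\end{proof}

The last lemma of this section will give both uniqueness and stability. From now on a function on $\R^d$, with $d\le7$, is also regarded as a function on $\R^7$ that is independent of the last $7-d$ variables. This does not change $P(u)$ or $E(\lambda,u)$.

Let $X$ be the space of measurable functions $v:\R^d\to\{-1,1\}$, with the topology of $L^1_{\rm loc}$. For a translation invariant Borel probability measure $\nu$ on $X$, put
\begin{equation}\label{Dnu}
D_\nu(r)=\int_X\frac1{|B|}\int_B\int_{S^6}|v(x+r\omega)-v(x)|\dd\omega\dd x\dd\nu(v).
\end{equation}
By invariance, this does not depend on the ball $B\subset\R^7$.

\begin{lemma}\label{lem5}
If $D_\nu(r)=\frac58r$ for $0<r<1$, then $\nu$-almost every $v$ consists of stripes of density $1$.
\end{lemma}

\begin{proof}
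For $0<s<1$ consider the nonnegative function
\[
|v(x)-v(x+sz)|+|v(x+sz)-v(x+z)|-|v(x)-v(x+z)|.
\]
Its average over $v$, over $x\in B$ and over the sphere $|z|=r<1$ is
\[
D_\nu(sr)+D_\nu\big((1-s)r\big)-D_\nu(r)=0.
\]
We apply this for rational $s$, and then use continuity in $s$ in $L^1_{\rm loc}$. It follows that almost every $v$ has the following property: for each $s\in(0,1)$ and almost every pair $(x,y)$ with $|x-y|<1$,
\begin{equation}\label{convex}
v(x)=v(y)\quad\Longrightarrow\quad v\big((1-s)x+sy\big)=v(x).
\end{equation}

Fix such a $v$, and let $A_\pm$ be the set of density points of $\{v=\pm1\}$. Let $x,y\in A_+$ with $|x-y|<1$. Choose $a$ and $a'$ independently and uniformly in $B(0,\epsilon)$, and put
\[
x'=x+a+sa',\qquad y'=y+a-(1-s)a'.
\]
The pair $(x',y')$ has an absolutely continuous distribution, and $v(x')=v(y')=1$ with probability tending to $1$ as $\epsilon\to0$. Since $(1-s)x'+sy'=(1-s)x+sy+a$, it follows from \eqref{convex} that $(1-s)x+sy\in A_+$. The same argument applies to $A_-$.

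Thus, in each open ball of radius $\hh$, the sets $A_+$ and $A_-$ are convex and disjoint, and they cover almost every point. By the separation theorem, either $v$ is constant in that ball, or it takes opposite constant values on the two sides of a hyperplane.

Let $\Sigma$ be the set of points near which $v$ is not almost everywhere constant. In each open ball of radius $\hh$, the set $\Sigma$ is empty or coincides with a single hyperplane. By moving the center of the ball along this hyperplane in steps shorter than $\hh$, we see that $\Sigma$ contains the whole hyperplane. No two such hyperplanes meet the same ball. Hence $\Sigma$ is a union of parallel hyperplanes at mutual distances at least $1$, and $v$ changes sign across each of them.

It remains to determine the spacing. Put
\[
F(x)=\int_{S^6}|v(x+\hh\omega)-v(x)|\dd\omega .
\]
The set $U=\{F>0\}$ is the union of the disjoint open slabs of width $1$ centered on the hyperplanes of $\Sigma$. At distance $t<\hh$ from $\Sigma$, the value of $F$ is twice the measure of $\{\omega_1>2t\}$. By \eqref{mean}, the integral of $F$ across each slab is $\frac5{16}$. So $F-\frac5{16}1_U$ is the derivative, in the normal direction, of a function bounded by $1$. Its mean over a ball of radius $R$ is therefore $O(1/R)$, uniformly in $v$.

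We integrate with respect to $\nu$ and let $R\to\infty$. The expected proportion of space covered by $U$ is found to be $\frac{16}5D_\nu(\hh)=1$. Hence almost surely the slabs cover almost all of space, and $v$ consists of stripes of density $1$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

The pattern $v(x)=u(x/p)$ satisfies $P(v)=1$ and $E(\lambda,u)=E(\lambda p^2,v)$. Also $S(\lambda,p)=S(\lambda p^2,1)$. We may therefore assume that $p=1$.

Let $C(z)=\langle u(x)u(x+z)\rangle$. Let $\Gamma$ be the reduced boundary of $\{u=1\}$ in $\T$, with unit normal $n$. The translation estimate for functions of bounded variation (see \cite[Chapter 3]{AFP}) gives
\[
|C(z+z')-C(z)|\le\big\langle|u(x+z')-u(x)|\big\rangle\le\frac2{|\T|}\int_\Gamma|z'\cdot n|\dd\mathcal H^{d-1}.
\]
We average over $S^6$ and use \eqref{mean}. The function $c(r)=\int_{S^6}C(r\omega)\dd\omega$ then has Lipschitz constant at most $\frac58$. Consequently
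\begin{equation}\label{defrho}
\rho(r)=c(r)-1+\tfrac58r
\end{equation}
is nondecreasing, with $\rho(0)=0$. Since $|a-a'|=1-aa'$ for $a,a'\in\{-1,1\}$, we also have
\begin{equation}\label{rhoD}
\rho(r)=\tfrac58r-D_\nu(r),
\end{equation}
where $\nu$ is the distribution of a uniformly random translate of $u$.

Now introduce the continuous functions
\[
w(t)=\sum_\xi|\hu(\xi)|^2\cos(2\pi|\xi|t),\qquad y(t)=w(t)-1+2t .
\]
From $C(z)=\sum|\hu(\xi)|^2e(\xi\cdot z)$ and rotation invariance we get $Aw=c$. By \eqref{mean} it follows that $Ay=\rho$. Lemma \ref{lem2} and \eqref{defL} give
\begin{equation}\label{chain}
E(\lambda,u)\ge\sum_\xi|\hu(\xi)|^2L(\lambda,|\xi|)=2\int_0^1m(\lambda,t)\,w(t)\dd t .
\end{equation}
For $u=s_1$ every frequency satisfies $|\xi|\in\Z+\hh$, so \eqref{chain} is an equality. In that case
\[
w(t)=\frac8{\pi^2}\sum_{n=0}^\infty\frac{\cos(2n+1)\pi t}{(2n+1)^2}=1-2t\qquad(0\le t\le1).
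\]
This shows that $S(\lambda,1)=2\int_0^1m(\lambda,t)(1-2t)\dd t$. We subtract this from \eqref{chain} and apply Lemma \ref{lem4}, to obtain
\begin{equation}\label{deficit}
E(\lambda,u)-S(\lambda,1)\ge2\int_0^1m(\lambda,t)\,y(t)\dd t\ge2\int_0^1m(\lambda,t)\,\rho(t)\dd t .
\end{equation}
Both $m$ and $\rho$ are nonnegative, and (i) is proved.

If $E(\lambda,u)=S(\lambda,1)$, then \eqref{deficit} and Lemma \ref{lem1} force $\rho=0$ on $[0,1]$. By \eqref{rhoD} and Lemma \ref{lem5}, $u$ consists of stripes. The converse is clear, so (ii) holds.

\begin{proof}[Proof of Corollary \ref{cor}]
By scaling we may take $\delta=1$. In (i) the pattern is not constant, so $p=P(u)>0$. Theorem \ref{thm1} gives
\[
e^{-\pi\lambda/4}\ge E(\lambda,u)\ge S(\lambda,p)\ge\frac8{\pi^2}e^{-\pi\lambda p^2/4}.
\]
Letting $\lambda\to\infty$, we find that $p\ge1$.

Suppose that $p=1$. From \eqref{defm} we have $m=(1-t)\Theta-\frac\lambda{2\pi}\Theta'$, and Poisson summation gives
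\begin{equation}\label{poisson}
\Theta(\lambda,t)=2\sum_{n=0}^\infty e^{-\pi\lambda(n+\frac12)^2}\cos(2n+1)\pi t .
\end{equation}
Hence $\lambda^{-1}e^{\pi\lambda/4}m(\lambda,t)\to\sin\pi t$ uniformly on $[0,1]$ as $\lambda\to\infty$. The left side of \eqref{deficit} is at most $e^{-\pi\lambda/4}$. It follows that $\int_0^1\rho(t)\sin\pi t\dd t=0$, and Lemma \ref{lem5} applies again.

In (ii) we may assume that $\{F=k\}$ has finite $\mathcal H^{d-1}$ measure. It then has Lebesgue measure zero. It contains the boundary of $\{F>k\}$, so $u=\sgn(F-k)$ is a pattern with
\[
P(u)\,|\T|\le\mathcal H^{d-1}(\{F=k\})
\]
(see \cite[Chapter 3]{AFP}). For any admissible polynomial $k_1$, the derivative of $\|F-k-\epsilon k_1\|_1$ at $\epsilon=0$ vanishes. This means that $\langle uk_1\rangle=0$. Now (i) gives the result.
\end{proof}

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

We first record the shape of $p\mapsto S(\lambda,p)$. Differentiating \eqref{ES} and using \eqref{poisson} and \eqref{triple}, we get
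\begin{equation}\label{Sprime}
\partial_pS(\lambda,p)=-\frac{2\lambda p}\pi\,\Theta(\lambda p^2,0)=-\frac{2\sqrt\lambda}\pi\prod_{n=1}^\infty(1-q^{2n})(1-q^{2n-1})^2,
\end{equation}
where now $q=e^{-\pi/(\lambda p^2)}$. So $S$ is strictly decreasing and strictly convex in $p$, and
\begin{equation}\label{slope}
\frac{1-S(\lambda,p)}p\ \text{ increases strictly to }\ \frac{2\sqrt\lambda}\pi\ \text{ as }p\downarrow0 .
\end{equation}

Let $P(u)=p>0$. By Theorem \ref{thm1} and \eqref{slope},
\begin{equation}\label{negpart}
\sum_{|\xi|\ge1}|\hu(\xi)|^2\big\{e^{-\pi\lambda}-e^{-\pi\lambda|\xi|^2}\big\}
\le e^{-\pi\lambda}\big\{1-E(\lambda,u)\big\}\le\frac{2p}\pi\sqrt\lambda\,e^{-\pi\lambda}.
\end{equation}
The right side is $\mu$-integrable. Therefore the negative terms of $\E_\mu(u)$ have a finite sum, and Tonelli's theorem gives
\begin{equation}\label{rep}
\E_\mu(u)=\int_0^\infty\big\{E(\lambda,u)-e^{-\pi\lambda}\big\}\dmu .
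\end{equation}
The series $\E_\mu(s_p)$ has finitely many positive terms, each of them finite. This proves (i) of Theorem \ref{thm2}. From \eqref{rep} we get
\begin{equation}\label{diff}
\E_\mu(u)-\E_\mu(s_p)=\int_0^\infty\big\{E(\lambda,u)-S(\lambda,p)\big\}\dmu .
\end{equation}
Since $\mu\ne0$, parts (ii) and (iii) follow from Theorem \ref{thm1}.

We turn to Theorem \ref{thm3}. By \eqref{Sprime} and \eqref{rep}, the function $\Phi(p)=\F(s_p)$ is strictly convex on $(0,\infty)$. By monotone convergence it tends to $f_\mu(0)$ as $p\to0$, and this is the energy of a constant pattern. For $p\ge2$ we have
\[
0\le e^{-\pi\lambda}-S(\lambda,p)\le e^{-\pi\lambda}\min\Big\{1,\frac{2p}\pi\sqrt\lambda\Big\}
\]
by \eqref{negpart}. Dominated convergence then shows that $\Phi(p)/p\to1$ as $p\to\infty$.

If $f_\mu(0)$ is finite, then by \eqref{slope}
\[
\frac{\Phi(p)-f_\mu(0)}p\ \text{ decreases strictly to }\ 1-\frac2\pi\int_0^\infty\lambda^{1/2}\dmu\ \text{ as }p\downarrow0 .
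\]
If $f_\mu(0)=\infty$, then $\int\lambda^{1/2}\dmu=\infty$ as well. So in case (i) we have $\Phi(p)>f_\mu(0)$ for all $p>0$. In case (ii) we have $\inf\Phi<f_\mu(0)$. The infimum is then attained at a unique point $p_*$, and every minimizing sequence for $\Phi$ converges to $p_*$. Parts (i) and (ii) now follow from Theorem \ref{thm2}.

For (iii), put $p_n=P(u_n)$. For large $n$ the pattern $u_n$ is not constant, and $\Phi(p_*)\le\Phi(p_n)\le\F(u_n)$. Thus $p_n\to p_*$, and the quantity \eqref{diff} for $u_n$ tends to $0$.

Let $v_n(x)=u_n(x/p_n)$, and let $\rho_n$ be the corresponding function \eqref{defrho}. Choose a compact interval $K\subset(0,\infty)$ with $\mu(K)>0$. Since $\rho_n$ is nondecreasing, \eqref{deficit} gives, for $0<r<1$,
\[
\E_\mu(u_n)-\E_\mu(s_{p_n})\ge2\rho_n(r)\int_K\int_r^1m(\lambda p_n^2,t)\dd t\dmu .
\]
The double integral has a positive limit. Hence $\rho_n(r)\to0$.

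Let $\nu_n$ be the distribution of a uniformly random translate of $v_n$. The expected total variation of this translate in a ball $B\subset\R^d$ is $2|B|$. By Markov's inequality and the compactness theorem for functions of bounded variation, the sequence $\nu_n$ is tight on $X$. Any subsequential limit $\nu$ is translation invariant. The integrand in \eqref{Dnu} is a bounded continuous function of $v$, so \eqref{rhoD} shows that $D_\nu(r)=\frac58r$ for $0<r<1$. By Lemma \ref{lem5}, $\nu$ is concentrated on stripes of density $1$.

It follows that $\nu_n(O)\to1$ for every open set $O\subset X$ that contains all such stripes. We undo the scaling and use $p_n\to p_*$. This gives (iii).

\section{Extremal spin configurations}

In this section we prove Theorem \ref{thm4}. Fix $h\ge2$ and $\lambda>0$, and put
\[
\theta(x)=\sum_{n\in\Z}e^{-\pi n^2/\lambda}e(nx)=\sqrt\lambda\sum_{k\in\Z}e^{-\pi\lambda(x+k)^2},\qquad\vartheta(x)=\frac{\theta(x)}{\theta(0)} .
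\]
Let $\kappa=\lambda/h^2$. Both $\beta(\kappa,x)$ and $L(\kappa,x)$ are $O(x^{-2})$. We may therefore sum \eqref{minor}, with parameter $\kappa$, over the points $h(x+k)$, $k\in\Z$, and apply the Poisson summation formula. The result is
\begin{equation}\label{periodic}
\theta(x)-\frac{\sqrt\lambda}h\sum_{|n|<h}m\Big(\kappa,\frac{|n|}h\Big)e(nx)=R(x)\cos^2\pi hx,
\end{equation}
where $R(x)=\sqrt\lambda\sum_k\beta(\kappa,h(x+k))$ is continuous, periodic and positive.

Let $c_0=\min R$ and choose $0<s<1$. Define
\[
M(x)=\frac1{\theta(0)}\Big\{\frac{\sqrt\lambda}h\sum_{|n|<h}m\Big(\kappa,\frac{|n|}h\Big)e(nx)+sc_0\cos^2\pi hx\Big\}
=a_0+2\sum_{n=1}^ha_n\cos2\pi nx .
\]
By Lemma \ref{lem1} every $a_n$ is nonnegative, and $a_h>0$. By \eqref{periodic} we have $M\le\vartheta$, with equality exactly on $Z=h^{-1}(\Z+\hh)$. The next lemma shows that a sum of $d$ copies of $M$, one for each coordinate, minorizes the theta function of $\Z^d$.

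\begin{lemma}\label{lem6}
For $\xi\in\R^d/\Z^d$ we have
\begin{equation}\label{cross}
\prod_{i=1}^d\vartheta(\xi_i)\ge M(0)-\sum_{i=1}^d\big\{M(0)-M(\xi_i)\big\}.
\end{equation}
Equality holds if and only if one coordinate of $\xi$ lies in $Z$ and the others are $0$.
\end{lemma}

\begin{proof}
Put $y=\sin^2\pi x$ and $q=e^{-\pi/\lambda}$. The triple product gives
\[
\vartheta(x)=\prod_{n=1}^\infty(1-\gamma_ny),\qquad\gamma_n=\frac{4q^{2n-1}}{(1+q^{2n-1})^2}\in(0,1).
\]
So $t=-\log\vartheta(x)$ is a strictly increasing and strictly convex function of $y$. Its inverse $y(t)$ is strictly increasing and strictly concave.

Let $t_1$ be the value of $t$ at $x=1/(2h)$. We define $\Psi$ on $[0,\infty)$ by
\[
\Psi(t)=\begin{cases}M(0)-M(x)&\text{if }t=-\log\vartheta(x)\text{ with }0\le x\le1/(2h),\\ M(0)-e^{-t}&\text{if }t\ge t_1 .\end{cases}
\]
We claim that $\Psi$ is strictly concave. In terms of Chebyshev polynomials,
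\[
M(0)-M(x)=2\sum_{n=1}^ha_n\big\{1-T_n(1-2y)\big\}.
\]
The polynomial $T_n$ is strictly increasing and convex on $[\cos(\pi/n),1]$, because $T_n'$ and $T_n''$ do not change sign there. This interval contains $1-2y=\cos2\pi x$ when $n\le h$ and $0\le x\le1/(2h)$. So on this range $M(0)-M(x)$ is a strictly increasing concave function of $y$, and $\Psi$ is strictly concave on $[0,t_1]$. It is also strictly concave on $[t_1,\infty)$. At $x=1/(2h)$ the function $\vartheta-M$ has a double zero, and $\mathrm{d}t/\mathrm{d}x\ne0$ there because $h\ge2$. Hence $\Psi$ is differentiable at $t_1$, and the claim follows.

Since $\Psi(0)=0$, the function $\Psi$ is subadditive, and strictly so when two of the summands are positive. From $M\le\vartheta$ we obtain, for all $x$ and all $t\ge0$,
\[
M(0)-M(x)\ge\Psi\big(-\log\vartheta(x)\big),\qquad\Psi(t)\ge M(0)-e^{-t}.
\]
With $\tau_i=-\log\vartheta(\xi_i)$, we conclude that
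\[
\sum_i\big\{M(0)-M(\xi_i)\big\}\ge\sum_i\Psi(\tau_i)\ge\Psi\Big(\sum_i\tau_i\Big)\ge M(0)-\prod_i\vartheta(\xi_i).
\]
This is \eqref{cross}. The inequality is strict if two coordinates of $\xi$ are nonzero. Otherwise it reduces to $\vartheta(\xi_i)\ge M(\xi_i)$ for a single index $i$.
\end{proof}

Let $\sigma$ be a spin configuration. Its autocorrelation is a finite sum
\[
C(z)=\big\langle\sigma(x)\sigma(x+z)\big\rangle=\sum_\xi|\widehat\sigma(\xi)|^2e(\xi\cdot z),\qquad\xi\in\R^d/\Z^d .
\]
Let $e_1,\dots,e_d$ be the coordinate vectors. We have $1-C(z)=\langle|\sigma(x+z)-\sigma(x)|\rangle$, and so
\begin{equation}\label{tri}
1-C(ne_i)\le n\big\{1-C(e_i)\big\},\qquad\sum_{i=1}^d\big\{1-C(e_i)\big\}=2P(\sigma).
\end{equation}
Put $H_\lambda(\sigma)=\sum_{z\ne0}e^{-\pi|z|^2/\lambda}C(z)$. By \eqref{cross} and \eqref{tri},
\begin{align}\label{latt}
\begin{split}
\theta(0)^{-d}\big\{1+H_\lambda(\sigma)\big\}&=\sum_\xi|\widehat\sigma(\xi)|^2\prod_{i=1}^d\vartheta(\xi_i)\\
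&\ge M(0)-2\sum_{i=1}^d\sum_{n=1}^ha_n\big\{1-C(ne_i)\big\}\\
&\ge M(0)-4P(\sigma)\sum_{n=1}^hna_n .
\end{split}
\end{align}
Both inequalities are equalities for stripes of width $h$.

Conversely, suppose that both are equalities. By Lemma \ref{lem6} we can write $\sigma(x)=\sum_i\sigma_i(x_i)$, where the $\sigma_i$ are real and satisfy $\sigma_i(n+h)=-\sigma_i(n)$. If two of them were nonzero, they would be nonconstant, and $\sigma$ would take at least three values. Thus $\sigma(x)=\sigma_i(x_i)$ for a single $i$. Since $a_h>0$, there is equality in \eqref{tri} for $n=h$, and this gives $P(\sigma)=1/h$. The sign changes of $\sigma_i$ therefore form a set of period $h$ and density $1/h$. So $\sigma$ consists of stripes of width $h$.

Write $\sigma_h$ for such stripes, and put $J_s(\lambda)=4\theta(0)^d\sum_nna_n>0$. We have shown that
\begin{equation}\label{final}
J_s(\lambda)P(\sigma)+H_\lambda(\sigma)\ge J_s(\lambda)P(\sigma_h)+H_\lambda(\sigma_h),
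\end{equation}
with equality only for stripes of width $h$. The function $J_s(\lambda)$ is continuous in $\lambda$, and it is affine and strictly increasing in $s$. Taking $\sigma=1$ in \eqref{final} gives
\[
J_s(\lambda)\le2h\sum_{z\ne0}e^{-\pi|z|^2/\lambda}.
\]
By the hypothesis on $W$, the right side is $\mu$-integrable and $\mu\ne0$. Hence
\[
I_h=\Big\{\int_0^\infty J_s(\lambda)\dmu:\ 0<s<1\Big\}
\]
is a nonempty open interval in $(0,\infty)$. Integrating \eqref{final} with respect to $\mu$ proves part (ii) of Theorem \ref{thm4}. Part (i) follows by restricting to configurations with $P(\sigma)=1/h$.

\end{document}
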